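\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{df}{Definition}[section]
\newtheorem{thm}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{lemma}[df]{Lemma}
\newtheorem{rem}[df]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\allowdisplaybreaks[1]

\begin{document}

\title[Conical self-shrinkers for surface diffusion]
{Existence of conical self-shrinkers\\ and collapsing loops\\
for surface diffusion of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study backward self-similar solutions for surface diffusion of plane
curves. We construct infinitely many non-compact self-shrinkers whose two
ends are asymptotic to rays. One of them is locally convex and has a single
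loop, and for the others the angle between the rays tends to zero. Each of
them is the blow-up limit of a flow of closed curves. In particular, a loop
of a closed curve can collapse at the type I rate while the rest of the
curve survives.
\end{abstract}

\section{Introduction}
Consider a family $\gamma(t)$ of immersed plane curves which moves by
\begin{equation}\label{SD}
V=-\kappa_{ss}\quad\mbox{on }\gamma(t).
\end{equation}
Here $s$ is the arc-length, the unit normal $N$ is the unit tangent rotated
by $\pi/2$, the curvature is $\kappa=\gamma_{ss}\cdot N$, and $V$ is the
velocity in the direction $N$. This law goes back to Mullins \cite{M} and is
also called the curve diffusion flow. For closed curves it decreases the
length and preserves the signed area.

A closed solution may become singular at a finite time $T$. Chou \cite{C}
showed that $\int\kappa^2\,ds$ then grows at least like $(T-t)^{-1/4}$.
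The singularity is of \emph{type I} if
\begin{equation}\label{typeI}
\int_{\gamma(t)}\kappa^2\,ds\le C(T-t)^{-1/4}.
\end{equation}
Chou proposed to study such singularities through \emph{self-shrinkers};
see the discussion by Wheeler \cite{W1}. These are the curves $X$ with
\begin{equation}\label{shr}
\kappa_{ss}=X\cdot N.
\end{equation}
Equivalently, $\lambda(t)X$ solves \eqref{SD} for $t<0$, where
\[
\lambda(t):=(-4t)^{1/4}.
\]

To explain our aim, we recall what is known about \eqref{shr}. The
lemniscate of Bernoulli is a solution \cite{EGMWW}; see \cite{AW} for recent
work on closed solitons of this and related flows. A closed self-shrinker
has zero signed area and vanishes at a point. It therefore cannot describe
the singularity seen in the computations of Escher, Mayer and Simonett
\cite{EMS}, in which the inner loop of a lima\c{c}on contracts and the outer
loop remains. For the curve shortening flow of locally convex curves,
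Angenent \cite{An} proved that a loop of this kind collapses faster than the
self-similar rate. A self-similar collapse under \eqref{SD} would require a
non-compact self-shrinker. In this direction, Rybka and Wheeler \cite{RW}
proved that entire graphs solving \eqref{shr} are lines under an additional
assumption.

As far as we know, it has been open whether \eqref{shr} has a non-flat
solution with asymptotically straight ends, and whether a closed curve can
develop a type I singularity without shrinking to a point. We answer both
questions affirmatively.

We call a non-flat solution $X:\R\to\R^2$ of \eqref{shr} a \emph{conical
self-shrinker} if, in some regular parameter $y$, the difference
$X(y)-\Lambda(y)$ and all its derivatives decay faster than any power as
$|y|\to\infty$. Here $\Lambda(y)=|y|e_\pm$ for $\pm y\ge0$, and $e_\pm$ are
unit vectors. We call $\Lambda$ the \emph{cone} of $X$.

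\begin{thm}\label{thm:main}
There is $j_0\in\mathbb{N}$ such that the following statements hold.
\begin{list}{}{\leftmargin=0.2cm}
\item[(i)] For $j=1$ and for every $j\ge j_0$, there exists a conical
self-shrinker $X_j$ which is symmetric about a line through the origin, and
whose curvature has exactly $2j-2$ zeros and $2j-1$ critical points.
\item[(ii)] The curve $X_1$ has positive curvature, its total curvature lies
in $(\pi,3\pi)$, and $e_+\neq e_-$. It has exactly one double point, at
which it crosses itself transversally.
\item[(iii)] The problem
\begin{equation}\label{drop}
\Psi^{(3)}=\sin\Psi,\quad |\Psi|\le\frac\pi2\ \mbox{ on }[0,\infty),\qquad
\Psi(0)=\frac\pi2,\quad\Psi''(0)=0
\end{equation}
has a unique solution, and $A:=\int_0^\infty(\Psi')^2\sin\Psi\,dz$ is
positive. Let $d_j$ be the distance from the origin to the middle critical
point of the curvature of $X_j$. Then $d_j\to\infty$, and the angle between
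$e_+$ and $e_-$ for $X_j$ is
\[
(4A+o(1))\,d_j^{-8/3}\quad\mbox{as }j\to\infty.
\]
\end{list}
\end{thm}

The second theorem says that these curves occur in flows of closed curves.
We write $\mathbb{S}=\R/L\mathbb{Z}$ and represent its points by
$x\in[-L/2,L/2]$.

\begin{thm}\label{thm:closed}
Let $X$ be a conical self-shrinker with curvature $\kappa_X$ and cone
$\Lambda$. Let $\Sigma:\mathbb{S}\to\R^2$ be a closed curve which is smooth
and regular for $x\ne0$ and equals $\Lambda$ near $x=0$. For any integer
$n\ge4$ and any $\e>0$, there exist $t_0<0$ and a smooth family of
immersions $\gamma(\cdot,t):\mathbb{S}\to\R^2$, $t_0<t<0$, which satisfies
\eqref{SD} and has the following properties.
\begin{list}{}{\leftmargin=0.2cm}
\item[(i)] As $t\uparrow0$, we have $\lambda^{-1}\gamma(\lambda y,t)\to X(y)$
in $C^\infty_{\rm loc}(\R)$, and
\[
\lambda\max|\kappa|\to\max|\kappa_X|,\qquad
\lambda\int_{\gamma(t)}\kappa^2\,ds\to\int_X\kappa_X^2\,ds.
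\]
In particular, $t=0$ is a singular time of type I.
\item[(ii)] The curves converge uniformly, and in $C^4$ away from $x=0$, to
a closed curve $\gamma(\cdot,0)$ of positive length with
\[
|\partial_x^i(\gamma(x,0)-\Sigma(x))|\le\e|x|^{n-i}
\quad\mbox{for }x\neq0,\ 0\le i\le4.
\]
\item[(iii)] If $X=X_1$ and $\Sigma$ is injective, we can arrange that
$\gamma(t)$ has exactly one double point for each $t<0$ and that
$\gamma(\cdot,0)$ is a Jordan curve. The rotation number of $\gamma(t)$ is
$2$ if $\Sigma$ is positively oriented, and $0$ otherwise.
\end{list}
\end{thm}

Thus there are lima\c{c}on-shaped curves whose inner loop collapses
self-similarly. The signed area of these solutions is not zero. Taking
$X=X_j$ with large $j$, we obtain type I singularities which leave a corner
with an arbitrarily small positive angle. Hence a classification of type I
singularities has to include infinitely many non-compact models.

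The proof of Theorem \ref{thm:main} adapts the method by which Kagaya and
Kohsaka \cite{KK} constructed traveling waves with contact angles. Following
\cite{KNV}, they used the tangent angle to reduce their problem to
$\Theta^{(3)}=c\sin\Theta$. They then combined a comparison principle for
this equation with integral identities and with the alternation of the zeros
of $\Theta,\Theta',\Theta''$. For a self-shrinker the curvature satisfies
$\kappa^{(3)}=-q\kappa$, where $q$ is the tangential component of $X$. The
unknown coefficient $q$ changes sign. We use comparison where $q<0$ and the
alternation of zeros where $q>0$, and we shoot from infinity. For large $j$,
the equation of \cite{KK} itself appears near the middle of $X_j$, and two
integral identities from \cite{KK} show that the angle of the cone is not
zero.

We mention some further related results. Problem \eqref{drop} describes one
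half of a symmetric translating curve. A properly immersed translator, the
grim raindrop, was first obtained by Ogden and Warren \cite{OW}, also by
shooting for the tangent angle. For surfaces of revolution, Bernoff,
Bertozzi and Witelski \cite{BBW} studied a family of conical pinch-off
profiles formally and numerically. Wheeler \cite{W2} recently constructed
the first of those profiles with computer assistance and realized it by
closed surfaces. That singularity is driven by the azimuthal curvature,
which is absent for plane curves. Conical self-shrinkers were realized by
closed Ricci flows in \cite{St} and by closed mean curvature flows in
\cite{LZ}. Theorem \ref{thm:closed} is of the same kind. As in \cite{W2}, we
use a polynomial weight which turns the outward drift in similarity
variables into damping. Our proofs do not use a computer.

The paper is arranged as follows. Section \ref{sec:profile} rewrites
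\eqref{shr} as a system of ODEs. In Section \ref{sec:initial} we solve this
system from infinity, with an amplitude $a>0$ as a parameter. Section
\ref{sec:zero} describes the zeros of the curvature and its derivatives,
and Section \ref{sec:est} gives estimates far from the origin. The shooting
in $a$ is carried out in Section \ref{sec:shoot}. Section \ref{sec:linear}
solves the linearized flow around an approximate closed solution, and
Section \ref{sec:main} completes the proofs.

\section{Profile equation of self-shrinker}\label{sec:profile}
We identify $\R^2$ with $\mathbb{C}$ and denote the derivative in the
arc-length $s$ by a prime. Write
\[
X'=e^{i\Theta},\qquad \kappa=\Theta',\qquad X=(q+ip)e^{i\Theta},
\]
so that $p=X\cdot N$. Then \eqref{shr} becomes
\begin{equation}\label{ODE}
\kappa''=p,\qquad p'=-\kappa q,\qquad q'=1+\kappa p.
\end{equation}
Conversely, if \eqref{ODE} holds and $\Theta'=\kappa$, then
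$X:=(q+ip)e^{i\Theta}$ satisfies $X'=e^{i\Theta}$ and \eqref{shr}. Put
$r:=|X|$. Since $(r^2/2)'=q$, the function $r$ grows at most linearly.
Hence every solution of \eqref{ODE} exists on $\R$ and is real analytic.

Direct differentiation gives
\begin{gather}
(\kappa\kappa'-q+s)'=(\kappa')^2,\label{id1}\\
G'=q\kappa^2,\qquad\mbox{where }G:=\tfrac12(\kappa')^2-\kappa p.\label{id2}
\end{gather}
The identity \eqref{id1} is the convexity formula of \cite{RW}. Where $r>0$,
we write $q+ip=re^{i\omega}$ and obtain
\begin{equation}\label{polar}
r'=\cos\omega,\qquad \omega'=-\kappa-\frac{\sin\omega}{r},\qquad
\kappa''=r\sin\omega.
\end{equation}
We say that a function \emph{decays rapidly} if it and all its derivatives
decay faster than any power.

\begin{lemma}\label{lem:reflect}
Let $(\kappa,p,q)$ solve \eqref{ODE} with $\kappa\not\equiv0$, and let
$\kappa$ and $q-s$ decay rapidly as $s\to-\infty$. If
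\begin{equation}\label{BC}
\kappa'(\mu)=q(\mu)=0
\end{equation}
for some $\mu$ with $X(\mu)\ne0$, then $X$ is a conical self-shrinker which
is symmetric about the line $\R X(\mu)$.
\end{lemma}

\begin{proof}
Normalize $\Theta(-\infty)=0$. Then $X(s)-s$ decays rapidly as
$s\to-\infty$. By \eqref{BC} and uniqueness for \eqref{ODE}, the functions
$\kappa$ and $p$ are even about $\mu$, and $q$ is odd. Thus
$X(2\mu-s)=-e^{2i\Theta(\mu)}\overline{X(s)}$, which is the mirror image of
$X(s)$ in $\R X(\mu)$. Any regular parameter $y$ which equals $s$ near
$-\infty$ and $s-2\mu$ near $+\infty$ has the required property.
\end{proof}

From now on we keep the normalization $\Theta(-\infty)=0$.

\section{Initial value problem at infinity}\label{sec:initial}
We use the following comparison principle, which is the linear form of the
monotonicity in \cite[Section 4]{KK}. Let $f^{(3)}=bf$ with a continuous
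function $b\ge0$. If $f,f',f''\ge0$ at some point, then these three
functions are non-negative and non-decreasing to the right of it. Indeed,
all Picard iterates of the corresponding first order system are
non-negative.

We begin with the linearization of \eqref{ODE} at a line.

\begin{lemma}\label{lem:k}
The equation $k^{(3)}=-sk$ has a solution which decays rapidly as
$s\to-\infty$ and satisfies
\[
k,\,k',\,k''>0,\qquad k''\ge\tfrac12|s|^{2/3}k\qquad\mbox{for }s\le0.
\]
\end{lemma}

\begin{proof}
Let $K(\cdot,\sigma)$ be the solution with the data $(0,0,1)$ at $s=\sigma$.
Normalize $K(\cdot,-l)$ so that its data at $s=0$ have unit length, and let
$l\to\infty$ along a subsequence. The limit $k\not\equiv0$ has non-negative
and non-decreasing $k,k',k''$ on $(-\infty,0]$. Hence $k'$, $k''$ and
$k^{(3)}=|s|k$ are integrable there, and $k,k',k''$ tend to $0$ at
$-\infty$. If $k$ had a zero in $(-\infty,0]$, it would vanish on a
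half-line. Thus $k>0$, and then $k''>0$ and $k'>0$.

Integrating $(kk''-(k')^2/2)'=|s|k^2$ and $(k'k'')'\ge|s|kk'$, we find
\[
(k')^2\le2kk'',\qquad k'k''\ge\tfrac12|s|k^2.
\]
Eliminating $k'$ gives $k''\ge|s|^{2/3}k/2$. It follows that
$(k')^2=2\int_{-\infty}^sk'k''\ge|s|^{2/3}k^2/2$, so
$k\le k(0)\exp(-c|s|^{4/3})$. The derivatives decay as well, by
$k'(s)\le k(s+1)$, $k''(s)\le k'(s+1)$ and the equation.
\end{proof}

\begin{prop}\label{prop:end}
There is a family of solutions $(\kappa,p,q)(\cdot\,;a)$ of \eqref{ODE},
depending continuously on $a>0$ in $C^\infty_{\rm loc}(\R)$, with the
following properties.
\begin{list}{}{\leftmargin=0.2cm}
\item[(i)] $\kappa$ and $q-s$ decay rapidly as $s\to-\infty$, and
$\kappa,\kappa',p>0>q$ near $-\infty$. Both statements hold locally
uniformly in $a$.
\item[(ii)] As $a\to0$, we have $\kappa/a\to k$ and $q\to s$ in
$C^\infty_{\rm loc}(\R)$, and $\Theta(s)=O(a)$ for each fixed $s$.
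\item[(iii)] For every large $a$ there is $S\ge5$ with $\kappa(-S;a)\ge1$.
\end{list}
\end{prop}

\begin{proof}
For $S\ge1$ we work on $(-\infty,-S]$ with the norm
$\|f\|:=\max_{0\le i\le2}\sup|f^{(i)}|/k^{(i)}$. Set
\[
\mathcal{C}(f)(s):=\int_{-\infty}^sK(s,\sigma)f(\sigma)
\Bigl(\int_{-\infty}^\sigma ff''\Bigr)d\sigma.
\]
If $f=k-a^2\mathcal{C}(f)$, then
\[
\kappa:=af,\qquad p:=\kappa'',\qquad q:=s+\int_{-\infty}^s\kappa\kappa''
\]
solve \eqref{ODE}. The comparison principle, applied to $K(\cdot,\sigma)$
and to $k/k''(\sigma)-K(\cdot,\sigma)$, gives
\[
0\le\partial_s^iK(s,\sigma)\le\frac{k^{(i)}(s)}{k''(\sigma)}
\quad\mbox{for }\sigma\le s\le0,\ 0\le i\le2.
\]
Since $\int_{-\infty}^\sigma kk''\le kk'(\sigma)$, Lemma \ref{lem:k} shows
that the trilinear map which defines $\mathcal{C}$ has norm at most
\[
\int_{-\infty}^{-S}\frac{k^2k'}{k''}\,d\sigma\le S^{-2/3}k(-S)^2.
\]
Therefore $f\mapsto k-a^2\mathcal{C}(f)$ is a contraction of the ball
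$\|f-k\|\le1/2$ whenever
\begin{equation}\label{small}
a^2S^{-2/3}k(-S)^2\le\tfrac1{14}.
\end{equation}
This holds for large $S$, uniformly for bounded $a$. By uniqueness, the
fixed points for different $S$ agree on their common domain. They depend
continuously on $a\ge0$, and $f=k$ for $a=0$. Extending the solutions to
$\R$, we obtain (i) and (ii).

For large $a$, define $S$ by $ak(-S)=2$. Then $S\to\infty$ as $a\to\infty$,
so \eqref{small} holds and $\kappa(-S)\ge ak(-S)/2=1$.
\end{proof}

\section{Zero points of $\kappa$ and its derivatives}\label{sec:zero}
In Sections \ref{sec:zero}--\ref{sec:shoot}, every solution belongs to the
family in Proposition \ref{prop:end}. As long as $q<0$, the comparison
principle keeps $\kappa,\kappa',p$ positive, and so $q'>1$. Hence $q$ has a
first zero $s_0=s_0(a)$. It is simple and continuous in $a$, and
\begin{equation}\label{first}
\kappa,\ \kappa',\ p>0\quad\mbox{on }(-\infty,s_0].
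\end{equation}
We denote the $j$-th zero of $\kappa'$ by $\mu_j=\mu_j(a)$ when it exists.

\begin{lemma}\label{lem:zeros}
Assume that $q\ge0$ on $[s_0,b]$, where $b=\infty$ is allowed. Then $r$ is
positive and non-decreasing on $[s_0,b]$. The zeros of $\kappa''$, $\kappa'$
and $\kappa$ up to $b$ are simple and appear in the cyclic order
$\kappa'',\kappa',\kappa,\kappa'',\dots$. If $b=\infty$, there are
infinitely many of them. The same statements on zeros hold for $k$ on $\R$.
\end{lemma}

\begin{proof}
The assertion on $r$ follows from $(r^2/2)'=q$ and $r(s_0)=p(s_0)>0$. We
start from a point with $\kappa\ge0$, $\kappa'>0$ and $p>0$, such as $s_0$.
While $p>0$, both $\kappa$ and $\kappa'$ increase, so the next zero is a
zero of $p$. If $b=\infty$ it is reached, since otherwise $q'\ge1$ and
$p'=-\kappa q\to-\infty$. At this zero $q=r>0$, and so $p'<0$.

Afterwards $p$ is negative and non-increasing as long as $\kappa>0$. Hence
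$\kappa'$ vanishes first and $\kappa$ next, both with negative derivative,
and both zeros are reached if $b=\infty$. At the zero of $\kappa$ we have
$\kappa'<0$ and $p<0$. Since \eqref{ODE} is invariant under
$(\kappa,p)\mapsto(-\kappa,-p)$, the argument can be repeated. For $k$ we
argue in the same way with $s$ in place of $q$.
\end{proof}

On $(-\infty,\mu_1)$ the curvature is positive and increasing. We can thus
use the Gauss map $\Theta$ as a parameter. With $R:=1/\kappa$,
\begin{equation}\label{gauss}
p_\Theta=-q,\qquad q_\Theta=R+p,\qquad q_{\Theta\Theta}+q=R_\Theta<0.
\end{equation}

\begin{lemma}\label{lem:turn}
If $\mu_1$ exists and $q\ge0$ on $[s_0,\mu_1]$, then
$\Theta(\mu_1)<3\pi/2$ and $q>0$ on $(s_0,\mu_1)$.
\end{lemma}

\begin{proof}
On $(-\infty,s_0]$ the angle $\omega$ goes from $\pi$ to $\pi/2$, and
$\omega'<-\kappa$ by \eqref{polar}. Thus $\Theta_0:=\Theta(s_0)<\pi/2$.
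Suppose that $\Theta(\mu_1)\ge\Theta_0+\pi$. Multiply the last relation in
\eqref{gauss} by $\sin(\Theta-\Theta_0)$ and integrate over
$[\Theta_0,\Theta_0+\pi]$. We find that the sum of the values of $q$ at the
two endpoints is negative, a contradiction.

A zero of $q$ in $(s_0,\mu_1)$ would be a local minimum. There
$q_{\Theta\Theta}\ge0$, which contradicts \eqref{gauss}.
\end{proof}

\section{Estimates of $\kappa$ and its derivatives}\label{sec:est}
Far from the origin, \eqref{polar} is close to the equation
$\Psi^{(3)}=\sin\Psi$ after a rescaling. For this equation we use two
identities from \cite{KK}:
\begin{equation}\label{idKK}
E'=(\Psi'')^2\ \mbox{ for }E:=\Psi'\Psi''+\cos\Psi,\qquad
\bigl(\Psi\Psi''-\tfrac12(\Psi')^2\bigr)'=\Psi\sin\Psi.
\end{equation}

\begin{lemma}\label{lem:limit}
{\rm(i)} If $\Psi^{(3)}=\sin\Psi$ and $|\Psi|\le\pi/2$ on $\R$, then
$\Psi\equiv0$.

\noindent{\rm(ii)} Problem \eqref{drop} has at most one solution, and $A>0$
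for this solution.
\end{lemma}

\begin{proof}
Let $|\Psi|\le\pi/2$ on a half-line. By interpolation all derivatives of
$\Psi$ are bounded there. Hence $E$ is bounded and $\Psi''\in L^2$. It
follows that $\Psi''$ and $\Psi^{(3)}$ tend to $0$ at infinity, and then so
do $\Psi$ and $\Psi'$. The convergence is exponential, because the
equilibrium $0$ is hyperbolic. In (i) we thus have $E(\pm\infty)=1$. Hence
$\Psi''\equiv0$, and $\Psi\equiv0$.

Let $D$ be the difference of two solutions of \eqref{drop}, ordered so that
$D'(0)>0$. Since the sine is increasing on $[-\pi/2,\pi/2]$, we have
$D^{(3)}\ge0$ as long as $D\ge0$. Thus $D(z)\ge D'(0)z$ for all $z\ge0$,
which is impossible. This proves uniqueness.

Put $\alpha:=\Psi'(0)\le0$. By \eqref{idKK},
\[
\int_0^\infty(\Psi'')^2\,dz=1,\qquad
\int_0^\infty\Psi\sin\Psi\,dz=\frac{\alpha^2}2,
\]
and in particular $\alpha\ne0$. For $|\Psi|\le\pi/2$ we have
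$(1-\cos\Psi)^2\le\sin^2\Psi\le\Psi\sin\Psi$. Integration by parts and the
Cauchy--Schwarz inequality now give
\[
A=\int_0^\infty\Psi''\cos\Psi\,dz
=|\alpha|-\int_0^\infty\Psi''(1-\cos\Psi)\,dz
\ge|\alpha|-\frac{|\alpha|}{\sqrt2}>0.\qedhere
\]
\end{proof}

We measure the size of the oscillation by
\[
m:=r^{2/3}\kappa^2+(\kappa')^2+r^{-2/3}p^2.
\]
Note that $m>0$ and $|G|\le m$. Where $q\ge0$ and $r>0$, we take
$\omega\in[-\pi/2,\pi/2]$.

\begin{lemma}\label{lem:compact}
{\rm(i)} If $q\ge0$ on $[s-1,s]$ and $r(s)\ge2$, then
$m(s)\le Cr(s)^{4/3}$ with an absolute constant $C$.

\noindent{\rm(ii)} Take a sequence of solutions and points $s_l$ such that
$q\ge0$ on $[s_l-1,s_l]$ and $r_l:=r(s_l)\to\infty$. Substitute
$s=s_l-r_l^{-1/3}z$. Then, along a subsequence and locally uniformly in
$z\in\R$,
\[
\omega\to\Psi,\qquad r_l^{-1/3}\kappa\to\Psi',\qquad
r_l^{-2/3}\kappa'\to-\Psi'',\qquad \frac{q+ip}{r_l}\to e^{i\Psi},
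\]
where $\Psi^{(3)}=\sin\Psi$ on $\R$ and $|\Psi|\le\pi/2$ on $[0,\infty)$.
\end{lemma}

\begin{proof}
Let $\ell:=r(s)^{-1/3}$. On $[s-\ell,s]$ we have $1\le r\le r(s)$. By
\eqref{polar}, the oscillation of $\Theta$ on this interval is at most
$\pi+1$, and $|\Theta^{(3)}|\le\ell^{-3}$. Interpolation gives
$\ell|\Theta'|+\ell^2|\Theta''|\le C$, which proves (i).

In (ii), put $\tilde\kappa:=r_l^{-1/3}\kappa$. Then $r/r_l\to1$ locally
uniformly in $z$, and \eqref{polar} reads
\[
\omega_z=\tilde\kappa+O(r_l^{-4/3}),\qquad
\tilde\kappa_{zz}=(r/r_l)\sin\omega.
\]
The data at $z=0$ are bounded by (i). The assertion follows from the
continuous dependence of solutions of ODEs.
\end{proof}

\begin{lemma}\label{lem:growth}
There exist $r_*\ge2$ and $C>0$ such that, if $q\ge0$ on $[s-1,s]$ and
$r(s)\ge r_*$, then
\[
m(s)+|G(s^-)|\le C\bigl(G(s)-G(s^-)\bigr),\qquad s^-:=s-r(s)^{-1/3}.
\]
\end{lemma}

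\begin{proof}
Otherwise there is a sequence as in Lemma \ref{lem:compact}(ii) for which
the inequality fails with $C=l$. Set
\[
f_l(z):=r_l^{1/3}m(s_l)^{-1/2}\,\kappa(s_l-r_l^{-1/3}z).
\]
Then $f_l^{(3)}=(q/r_l)f_l$, and the data of $f_l$ at $z=0$ have unit
length. A subsequence converges in $C^2([0,1])$ to a solution
$f\not\equiv0$ of $f^{(3)}=(\cos\Psi)f$. In particular
$|G(s_l^-)|\le C'm(s_l)$. By \eqref{id2},
\[
\frac{G(s_l)-G(s_l^-)}{m(s_l)}\to\int_0^1f^2\cos\Psi\,dz.
\]
The integrand is non-negative and analytic. It does not vanish identically,
since the constants $\pm\pi/2$ do not solve $\Psi^{(3)}=\sin\Psi$. Hence
the limit is positive, a contradiction.
\end{proof}

\begin{prop}\label{prop:decay}
There exist $S_*,a_*,c,C>0$ with the following property. If $a\le a_*$,
$b\ge S_*$ and $q\ge0$ on $[s_0,b]$, then $r\geq1$ on $[S_*,b]$ and
\begin{equation}\label{decay}
m(s)\le Cr(b)^{4/3}e^{-cz(s)},\qquad z(s):=\int_s^br^{1/3}\,d\sigma,
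\end{equation}
for $s\in[S_*,b]$. Moreover,
\begin{equation}\label{asmall}
r(b)\le b+C,\qquad a\le Ce^{-cb}.
\end{equation}
\end{prop}

\begin{proof}
The function $(k')^2/2-kk''$ has the derivative $sk^2$. By Lemma
\ref{lem:zeros} it is positive at the first zero of $k'$, which is a
positive number, and hence from there on. By Proposition
\ref{prop:end}(ii), we can fix a large $S_*$ and then a small $a_*$ such
that, for $a\le a_*$,
\[
s_0<S_*-1,\qquad G(S_*-1)>0,\qquad r(S_*-1)\ge r_*,\qquad m(S_*)\ge ca^2.
\]
Then $G$ is positive and non-decreasing on $[S_*-1,b]$. Lemma
\ref{lem:growth} gives
\[
m(s)\le CG(s),\qquad G(s^-)\le(1-c)G(s)\qquad\mbox{for }s\in[S_*,b].
\]
We iterate the map $s\mapsto s^-$ starting from $b$. Each step increases
$z$ by at most $1$, because $r$ is non-decreasing. Thus
$G(s)\le Ce^{-cz(s)}G(b)$ with a new constant $c$. Since
$G(b)\le m(b)\le Cr(b)^{4/3}$ by Lemma \ref{lem:compact}(i), we obtain
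\eqref{decay}.

The first bound in \eqref{asmall} follows from $|r'|\le1$. The second
follows from \eqref{decay} at $s=S_*$ and $z(S_*)\ge b-S_*$, after
decreasing $c$.
\end{proof}

The last lemma of this section excludes a tangency of $q$ to zero before a
critical point of the curvature.

\begin{lemma}\label{lem:notouch}
Let $a$ be sufficiently small. If $\kappa'(b)=0$ and $q\ge0$ on $[s_0,b]$,
then $q>0$ on $(s_0,b)$.
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence $a_l\to0$, with $q(s_l)=0$ and
$s_0<s_l<b_l$. By Proposition \ref{prop:end}(ii) and the monotonicity of
$r$, we have $s_l\to\infty$ and $r_l:=r(s_l)\to\infty$. Since $s_l$ is a
local minimum of $q$, we have $\kappa p=-1$ there, that is,
$|\kappa(s_l)|=1/r_l$.

Let $\Psi$ be the limit in Lemma \ref{lem:compact}(ii). Up to a change of
sign, $\Psi(0)=\pi/2$ and $\Psi'(0)=0$, so $E(0)=0$. Since
$\Psi^{(3)}(0)=1$ and $\Psi\le\pi/2$ on $[0,\infty)$, we must have
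$\Psi''(0)<0$. Therefore $E<0$ on $(-\infty,0)$.

Let $[z_0,\infty)$ be the maximal half-line on which $|\Psi|\le\pi/2$. Then
$z_0<0$, and $z_0$ is finite by Lemma \ref{lem:limit}(i). On $[z_0,0)$ we
have $\Psi'\Psi''=E-\cos\Psi<0$. Hence there is $z_1<z_0$ such that
$\Psi''\neq0$ on $[z_1,0]$ and $\cos\Psi(z_1)<0$.

For large $l$, it follows that $\kappa'\ne0$ on
$[s_l,s_l+r_l^{-1/3}|z_1|]$ and that $q<0$ at the right endpoint of this
interval. The first property places the interval to the left of $b_l$. The
second then contradicts $q\ge0$ on $[s_0,b_l]$.
\end{proof}

\section{Shooting with respect to $a$}\label{sec:shoot}
For $j\in\mathbb{N}$, define
\begin{align*}
J_j&:=\{a>0\mid\mu_j(a)\mbox{ exists and }q>0\mbox{ on }(s_0,\mu_j]\},\\
a_j&:=\sup\{a>0\mid(0,a)\subset J_j\}.
\end{align*}
Clearly $J_{j+1}\subset J_j$. The set $J_j$ is open, because $s_0$ and
$\mu_1,\dots,\mu_j$ are simple zeros. By Proposition \ref{prop:end}(ii) and
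Lemma \ref{lem:zeros} for $k$, it contains all small $a$. Thus $a_j>0$.

\begin{lemma}\label{lem:aj}
We have $a_1<\infty$, and $a_j\to0$ as $j\to\infty$.
\end{lemma}

\begin{proof}
Let $a\in J_1$. Integrating \eqref{id1} over $(-\infty,\mu_1]$, we get
\[
\mu_1=q(\mu_1)+\int_{-\infty}^{\mu_1}(\kappa')^2\,ds>0.
\]
If $\kappa(-S)\ge1$ for some $S\ge5$, then $\kappa\ge1$ on $[-S,0]$, and so
$\Theta(\mu_1)>5>3\pi/2$. This contradicts Lemma \ref{lem:turn}. By
Proposition \ref{prop:end}(iii), the set $J_1$ is bounded.

Now fix $a\le a_*$. By \eqref{asmall}, the numbers $b$ with $q\ge0$ on
$[s_0,b]$ are bounded above. The analytic function $\kappa'$ has only
finitely many zeros below this bound. Hence $a\notin J_j$, and so
$a_j\le a$, for all large $j$.
\end{proof}

\begin{prop}\label{prop:shoot}
Let $j=1$ or let $j$ be sufficiently large. Then, for $a=a_j$, the zero
$\mu_j$ exists and
\[
q>0\ \mbox{ on }(s_0,\mu_j),\qquad q(\mu_j)=0.
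\]
\end{prop}

\begin{proof}
Choose a sequence $a\uparrow a_j$ along which $\mu_j(a)$ tends to some
$b\le\infty$. Then $q(\cdot\,;a_j)\ge0$ on $[s_0,b]$. By Lemma
\ref{lem:zeros}, the zeros of $\kappa'(\cdot\,;a_j)$ up to $b$ are simple,
and there are infinitely many of them if $b=\infty$. Simple zeros persist
under perturbation, and by \eqref{first} none can enter from $-\infty$.
Hence $b<\infty$ and $b=\mu_j(a_j)$.

Since $J_j$ is open, $a_j\notin J_j$. Thus $q$ vanishes somewhere in
$(s_0,\mu_j]$. It does not vanish in $(s_0,\mu_j)$, by Lemma \ref{lem:turn}
for $j=1$, and by Lemmas \ref{lem:notouch} and \ref{lem:aj} for large $j$.
\end{proof}

\section{Linearized problem for closed curves}\label{sec:linear}
In this section we fix $X$, $\Sigma$ and $n$ as in Theorem
\ref{thm:closed}. After a dilation we may assume that $\Sigma=\Lambda$ for
$|x|\le4$. Let $\chi_i(x)$ be a smooth function which equals $1$ for
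$|x|\le i$ and $0$ for $|x|\ge i+1$. We put
\[
y:=x/\lambda,\qquad\langle y\rangle:=(1+y^2)^{1/2},\qquad
\rho:=\lambda\langle y\rangle=(x^2+\lambda^2)^{1/2}.
\]

\subsection{An approximate solution}
For $x\neq0$, the equation $\partial_t\Sigma=-\kappa_{ss}N$ determines
recursively a formal power series in $t$ with constant term $\Sigma(x)$.
Its other coefficients vanish for $0<|x|\le4$, where the curve is straight.
By Borel's lemma, this is the Taylor series at $t=0$ of a smooth family
$\Sigma(x,t)$ which equals $\Lambda(x)$ for $|x|\le4$. We set
\[
\gamma_*(x,t):=\Sigma(x,t)+\chi_3(x)\bigl(\lambda X(x/\lambda)-\Lambda(x)\bigr).
\]
For $t<0$ close to $0$ this is a smooth closed immersed curve, and it equals
$\lambda X(x/\lambda)$ for $|x|\le3$. The rapid decay of $X-\Lambda$ has two
consequences. First, the residual $\cR:=V+\kappa_{ss}$ of $\gamma_*$, which
vanishes for $|x|\le3$, is smooth up to $t=0$ and vanishes to infinite order
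there. Second,
\begin{equation}\label{bdd}
|\partial_x\gamma_*|\ge c,\qquad
|\partial_x^i\partial_t^l\gamma_*|\le C_{il}\,\rho^{1-i-4l}
\quad\mbox{for }i+l\ge1.
\end{equation}

Let $s,\kappa,N,V$ refer to $\gamma_*$, and let $D_t$ be the time derivative
along its normal trajectories. Suppose that $|\kappa h|<1$. The tangent of
$\gamma_*+hN$ has the components $(1-\kappa h,h_s)$ in the frame of
$\gamma_*$, and $D_tN=-V_s\,\partial_s\gamma_*$. Hence $\gamma_*+hN$
satisfies \eqref{SD} if and only if
\[
D_th+V+\frac{hh_sV_s}{1-\kappa h}
+\frac{\sqrt{(1-\kappa h)^2+h_s^2}}{1-\kappa h}\,
(\kappa_{ss})[\gamma_*+hN]=0,
\]
where the last factor is the quantity $\kappa_{ss}$ of the new curve. We
write this equation as
\begin{gather}
\cL h+\cR+Q(h)=0,\label{heq}\\
\cL h:=D_th+(h_{ss}+\kappa^2h)_{ss}+\kappa\kappa_{ss}h+(\kappa\kappa_sh)_s.
\notag
\end{gather}
The remainder $Q(h)$ is a smooth function of $h,\dots,\partial_x^4h$ which
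vanishes to second order at $h=0$.

Fix an exponent $\nu\in(0,1)$, and let $C^{l+\nu}$ denote the parabolic
H\"older spaces in which $\partial_t$ has order four. For a function $f$ on
$\mathbb{S}\times[t_0,0)$, we define
\[
\|f\|_{l,\sigma}:=\sup_{(x,t)}\rho^{-\sigma}
\bigl\|f(x+\rho\,\cdot\,,t+\rho^4\,\cdot\,)\bigr\|_{C^{l+\nu}(Z)},
\qquad\rho=\rho(x,t).
\]
Here $Z$ is the part of $(-1/8,1/8)\times(-8^{-4},0]$ on which the function
is defined. By \eqref{bdd}, after this rescaling $\cL$ is uniformly
parabolic, and the coefficients of $\cL$ and $Q$ are bounded with all their
derivatives. The rescaled $Q(h)$ is $\rho^{-3}$ times a quadratically small
function of $h/\rho$. Since $\rho^{-3}\rho^{2(n-1)}\le C\rho^{n-3}$, we
obtain for small $h,\tilde h$
\begin{equation}\label{Q}
\|Q(h)-Q(\tilde h)\|_{0,n-3}\le
C(\|h\|_{4,n}+\|\tilde h\|_{4,n})\|h-\tilde h\|_{4,n}.
\end{equation}
Here and below, constants do not depend on $t_0$.

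We use two standard Schauder estimates \cite{Ei,So} for operators
$P=\partial_t+\sum_{i\le4}b_i\partial_x^i$ with $b_4\ge c>0$ and with
coefficients bounded in $C^\infty$.
\begin{list}{}{\leftmargin=1cm}
\item[(S1)] If $u\in L^2$ solves $Pu=g$ in the sense of distributions on a
backward cylinder $Z_2$, and $Z_1$ is a smaller backward cylinder with the
same top center, then
$\|u\|_{C^{4+\nu}(Z_1)}\le C(\|g\|_{C^\nu(Z_2)}+\|u\|_{L^2(Z_2)})$.
\item[(S2)] On $\mathbb{S}\times[t_0,0]$ with $|t_0|\le1$, the problem
$Pu=g$, $u(\cdot,t_0)=0$ has a unique solution, and
$\|u\|_{C^{4+\nu}}\le C\|g\|_{C^\nu}$.
\end{list}

\subsection{The problem on the self-shrinker}
Let $\cL_X$ be the operator $\cL$ for the exact solution
$\lambda X(x/\lambda)$ on $\R\times(-\infty,0)$. In the variables $y$ and
$\tau:=-\log\lambda$, we have
$\lambda^4D_t=\partial_\tau+|X_y|^{-2}(X\cdot X_y)\partial_y$. Hence
\[
\lambda^4\cL_X=\partial_\tau-\cA,\qquad
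\cA=-\partial_y^4-y\partial_y+\mathcal{B}.
\]
The operator $\mathcal{B}$ has order at most four, and its coefficients are
independent of $\tau$ and decay rapidly. The leading coefficient of $\cA$ is
$-|X_y|^{-4}$. Let $H:=L^2(\R,\varpi\,dy)$ with
$\varpi:=\langle y\rangle^{-2n-6}$. The domain of $\cA$ consists of all $u$
with $u,u_y,u_{yy},\cA u\in H$.

\begin{lemma}\label{lem:res}
There is $\beta\in(n+\frac12,n+1)$ such that $(\zeta-\cA)^{-1}$ exists and
is uniformly bounded on $H$ for ${\rm Re}\,\zeta=-\beta$.
\end{lemma}

\begin{proof}
Let $u$ have compact support. The drift term contributes
$\frac12\int(y\varpi)_y|u|^2\,dy$ to ${\rm Re}\,(\cA u,u)_H$, and
$(y\varpi)_y/(2\varpi)\to-n-\frac52$ as $|y|\to\infty$. After integration
by parts, the other terms give $-\int|X_y|^{-4}|u_{yy}|^2\varpi\,dy$ and a
sum of integrals of
$b(y)\,\partial_y^iu\,\partial_y^l\bar u\,\varpi$. In these integrals
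$i,l\le2$, $i+l\le3$, and $b$ is bounded and tends to $0$ at infinity. By
interpolation there are $c,C_0>0$ and a bounded interval $I$ such that
\begin{equation}\label{garding}
{\rm Re}\,(\cA_0u,u)_H\le-c\|u_{yy}\|_H^2-(n+2)\|u\|_H^2,\qquad
\cA_0:=\cA-C_0\mathbf{1}_I.
\end{equation}
This extends to the domain of $\cA$. Indeed, apply it to $\chi_1(y/l)u$ and
let $l\to\infty$. The commutator terms tend to zero after one integration
by parts, since $y\partial_y[\chi_1(y/l)]$ is bounded and supported in
$|y|\ge l$.

Let ${\rm Re}\,\zeta>-n-2$. By \eqref{garding}, $\zeta-\cA_0$ is injective.
It is also surjective: we solve in $H^2_0(-l,l)$ by the Lax--Milgram theorem
and take a weak limit. The inverse is holomorphic in $\zeta$. For
${\rm Re}\,\zeta\ge-n-1$, it is uniformly bounded from $H$ to $H$ and to
$H^2(I)$. In particular,
\[
\mathcal{K}(\zeta):=C_0\mathbf{1}_I(\zeta-\cA_0)^{-1}
\]
is compact on $H$. If $u=(\zeta-\cA_0)^{-1}f$ with $\|f\|_H\le1$ and
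${\rm Re}\,\zeta\ge-n-1$, then $u$ is bounded in $H^2(I)$, and
$\zeta u=f+\cA_0u$ is bounded in $H^{-2}(I)$. By interpolation,
$\|\mathcal{K}(\zeta)\|\to0$ as $|\zeta|\to\infty$ in this half-plane.

The analytic Fredholm theorem \cite[Theorem VI.14]{RS} states that, for a
holomorphic family of compact operators on a connected open set,
$1-\mathcal{K}(\zeta)$ is either nowhere invertible or invertible outside a
discrete set. Hence only finitely many $\zeta$ with
${\rm Re}\,\zeta\ge-n-1$ are exceptional. We choose a line
${\rm Re}\,\zeta=-\beta$ which avoids them, and use
$(\zeta-\cA)^{-1}=(\zeta-\cA_0)^{-1}(1-\mathcal{K}(\zeta))^{-1}$.
\end{proof}

\begin{lemma}\label{lem:inner}
For $g$ on $\mathbb{S}\times[t_0,0)$ there is a function $h_1$ on
$\{|x|\le3\}\times[t_0,0)$, depending linearly on $g$, such that
$\cL h_1=g$ there and $\|h_1\|_{4,n}\le C\|g\|_{0,n-3}$.
\end{lemma}

\begin{proof}
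Define $\tilde g$ on $\R\times(-\infty,0)$ as the product of
$\chi_3(x)g(x,\max\{t,t_0\})$ and a fixed cut-off function in $t$ which
equals $1$ for $t\ge-1/2$ and $0$ for $t\le-1$. Since $\rho$ decreases in
$t$ and $n-3\ge1$, we have $\|\tilde g\|_{0,n-3}\le C\|g\|_{0,n-3}$. In
particular,
\[
|\lambda^4\tilde g|\le C\|g\|_{0,n-3}\,e^{-(n+1)\tau}\langle y\rangle^{n-3},
\]
and $\tau$ is bounded below on the support of $\tilde g$. Thus
$e^{\beta\tau}\lambda^4\tilde g\in L^2(\R;H)$.

We apply the Fourier transform in $\tau$, Lemma \ref{lem:res} and
Plancherel's theorem, and take the real part. This gives a distributional
solution of $\cL_Xh_1=\tilde g$ with
\[
\iint h_1^2\,\lambda^{2n+1-2\beta}\rho^{-2n-6}\,dx\,dt
=\int\|e^{\beta\tau}h_1\|_H^2\,d\tau\le C\|g\|_{0,n-3}^2.
\]
Here we used $dy\,d\tau=\lambda^{-5}dx\,dt$. The power of $\lambda$ is
negative. Hence, in any region where $\rho$ is bounded, the mean of $h_1^2$
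over a backward cylinder of size comparable to $\rho$ is at most
$C\rho^{2n+1}\|g\|_{0,n-3}^2$. The assertion follows from (S1) after
rescaling, because $\cL=\cL_X$ for $|x|\le3$.
\end{proof}

\subsection{The problem on the closed curve}

\begin{prop}\label{prop:inverse}
If $|t_0|$ is sufficiently small, there is a linear operator $\mathcal{G}$
on functions on $\mathbb{S}\times[t_0,0)$ such that
\[
\cL\mathcal{G}g=g,\qquad\|\mathcal{G}g\|_{4,n}\le C\|g\|_{0,n-3}.
\]
\end{prop}

\begin{proof}
Take $h_1$ from Lemma \ref{lem:inner}. The function
$g_1:=g-\cL(\chi_2h_1)$ vanishes for $|x|\le2$, and
$\|g_1\|_{C^\nu}\le C\|g\|_{0,n-3}$. For $|x|\ge1/2$ the coefficients of
$\cL$ are smooth up to $t=0$. We can therefore choose a fixed operator $P$
as in (S2) which equals $\cL$ for $|x|\ge1$. Let $Pw=g_1$ and
$w(\cdot,t_0)=0$, and set
\[
\mathcal{G}_0g:=\chi_2h_1+(1-\chi_1)w.
\]
Then $\|\mathcal{G}_0g\|_{4,n}\le C\|g\|_{0,n-3}$ and
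\[
\cL\mathcal{G}_0g=g-[\cL,\chi_1]w.
\]
The commutator is supported in $1\le|x|\le2$ and involves only
$\partial_x^iw$ with $i\le3$. Since $w$ vanishes at $t=t_0$, the $C^\nu$
norms of these derivatives are at most $o(1)\|w\|_{C^{4+\nu}}$ as
$t_0\to0$. Hence $\cL\mathcal{G}_0$ is within distance $1/2$ of the identity
for the norm $\|\cdot\|_{0,n-3}$ if $|t_0|$ is small. We put
$\mathcal{G}:=\mathcal{G}_0(\cL\mathcal{G}_0)^{-1}$.
\end{proof}

\section{Proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}{\rm(i)}]
Let $X_j$ be the curve with $a=a_j$. By Proposition \ref{prop:shoot}, it
satisfies \eqref{BC} at $\mu_j$, and $r(\mu_j)>0$ by Lemma \ref{lem:zeros}.
Thus Lemma \ref{lem:reflect} applies. By Lemma \ref{lem:zeros}, each of
$\kappa$ and $\kappa'$ has $j-1$ zeros in $(-\infty,\mu_j)$, and
$\kappa(\mu_j)\neq0$. The numbers of zeros on $\R$ follow by symmetry.
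\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}{\rm(ii)}]
The curvature of $X_1$ is positive, and its total curvature is $2\Delta$
with $\Delta:=\Theta(\mu_1)$. Lemma \ref{lem:turn} gives $\Delta<3\pi/2$.
From \eqref{gauss} and $\kappa'(\mu_1)=0$, we get
\[
0=\int_{-\infty}^{\mu_1}p\,ds=\int_0^\Delta p\,(q_\Theta-p)\,d\Theta
=\int_0^\Delta(p_\Theta^2-p^2)\,d\Theta.
\]
The boundary term $pq$ vanishes at both ends, and $p=0$ at $\Theta=0$. If
$\Delta\le\pi/2$, Wirtinger's inequality forces $p$ to be a multiple of
$\sin\Theta$. Then $R=-p-p_{\Theta\Theta}=0$, which is impossible. Hence
$\pi/2<\Delta<3\pi/2$.

We parametrize one half of $X_1$ by $\vartheta:=\Delta-\Theta\in[0,\Delta)$.
The radius of curvature $R$ is strictly increasing in $\vartheta$. The
signed distance from the axis of symmetry is
\[
Y(\vartheta)=\int_0^\vartheta R(\vartheta')\cos\vartheta'\,d\vartheta'.
\]
It increases on $[0,\pi/2]$ and then decreases to $-\infty$. Since
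$\cos\Delta\ne0$, the asymptotic ray is not on the axis, and so
$e_+\ne e_-$. If $\Delta>\pi$, then $Y(\pi)<0$ by the monotonicity of $R$.
In all cases, therefore, $Y$ has exactly one positive zero $\vartheta_c$,
and $\vartheta_c\in(\pi/2,\pi)$. At this point the two halves cross
transversally.

The arc $0\le\vartheta\le\vartheta_c$ and its mirror image form a convex
loop with one corner, and the radius of curvature of this loop is at most
$R(\vartheta_c)$. Blaschke's rolling theorem \cite{Bl} says that such a
curve lies in the disc of radius $R(\vartheta_c)$ tangent from the inner
side to any support line at its point of contact. In particular, the loop
lies in the closed osculating disc at $\vartheta_c$. The Tait--Kneser
theorem \cite{GTT} says that the osculating circles of an arc with strictly
monotone positive curvature are disjoint and nested. Hence the tail
$\vartheta>\vartheta_c$ is simple and lies outside that disc. By symmetry,
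the other tail also avoids the loop. The two tails lie on opposite sides of
the axis, so there is no further double point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}{\rm(iii)}]
Since $a_j\to0$ and $q(\mu_j)=0$, Proposition \ref{prop:end}(ii) and the
monotonicity of $r$ give $\mu_j\to\infty$ and $d_j=r(\mu_j)\to\infty$. We
apply Lemma \ref{lem:compact}(ii) at the points $\mu_j$. Up to a sign,
every limit solves \eqref{drop}. Together with Lemma \ref{lem:limit}(ii),
this proves that \eqref{drop} has a unique solution $\Psi$ and that $A>0$.

On $[S_*,\mu_j]$, the polar angle $\varphi:=\Theta+\omega$ of $X_j$
satisfies $\varphi'=-\kappa''/r^2$ by \eqref{polar}, and
$\varphi(S_*)=O(a_j)$. We integrate by parts twice, using
$(r^{-2})'=-2qr^{-4}$. The boundary terms vanish at $\mu_j$ by \eqref{BC},
and they are $O(a_j)$ at $S_*$. Thus
\begin{equation}\label{angle}
\varphi(\mu_j)=2\int_{S_*}^{\mu_j}\frac{\kappa^2p}{r^4}\,ds
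+2\int_{S_*}^{\mu_j}\frac{\kappa}{r^4}\Bigl(1-\frac{4q^2}{r^2}\Bigr)ds
+O(a_j).
\end{equation}
By \eqref{asmall}, $a_j\le Ce^{-cd_j}$.

In the integrals we use the variable $z$ of \eqref{decay} with $b=\mu_j$.
Since $r\ge1$ and $d_j-r\le\mu_j-s\le z$, we have $1\le d_j/r\le1+z$. Hence
\eqref{decay} gives, with new constants,
\[
\frac{|\kappa|}{r^{13/3}}\le Cd_j^{-4}e^{-cz},\qquad
\frac{\kappa^2|p|}{r^{13/3}}\le Cd_j^{-8/3}e^{-cz}.
\]
As $|ds|=r^{-1/3}|dz|$, the second integral in \eqref{angle} is
$O(d_j^{-4})$. For bounded $z$, we have $r/d_j\to1$ and
$z-d_j^{1/3}(\mu_j-s)\to0$. Lemma \ref{lem:compact}(ii) then shows that,
along any subsequence on which $\omega(\mu_j)=\pm\pi/2$ has a fixed sign,
\[
d_j^{8/3}\kappa^2p\,r^{-13/3}\to\pm(\Psi')^2\sin\Psi.
\]
By dominated convergence, $d_j^{8/3}|\varphi(\mu_j)|\to2A$.

One ray of the cone is the negative real axis. The other is its mirror image
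in the line with polar angle $\varphi(\mu_j)$. For large $j$, the angle
between them is therefore $2|\varphi(\mu_j)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
The residual $\cR$ is supported in $|x|\ge3$ and vanishes to infinite order
at $t=0$. Hence $\|\cR\|_{0,n-3}\to0$ as $t_0\to0$. By \eqref{Q} and
Proposition \ref{prop:inverse}, the map
\[
h\mapsto-\mathcal{G}\bigl(\cR+Q(h)\bigr)
\]
is a contraction of a small ball for the norm $\|\cdot\|_{4,n}$ if $|t_0|$
is small. Its fixed point solves \eqref{heq} and satisfies
\begin{equation}\label{hsmall}
|\partial_x^ih|\le\delta\rho^{n-i}\quad(0\le i\le4),\qquad
\delta\to0\ \mbox{ as }t_0\to0.
\end{equation}
Thus $\gamma:=\gamma_*+hN$ is a family of immersions which satisfies
\eqref{SD}. It is smooth for $t>t_0$ by parabolic regularity.

By \eqref{hsmall}, $\lambda^{-1}h(\lambda y,t)\to0$ locally in $C^4$, and
the rescaled interior estimates improve this to $C^\infty_{\rm loc}$.
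Moreover, the curvatures of $\gamma$ and $\gamma_*$ differ by
$O(\rho^{n-2})$, and the ratio of their length elements is
$1+O(\rho^{n-1})$. The curvature of $\gamma_*$ equals
$\lambda^{-1}\kappa_X(x/\lambda)$ for $|x|\le3$ and is bounded elsewhere.
This proves (i).

For $x\ne0$, the functions $\partial_x^ih$ with $i\le4$ are locally
uniformly H\"older continuous up to $t=0$. Also $\gamma_*(\cdot,t)$
converges to $\Sigma$ uniformly, and smoothly away from $x=0$. Hence (ii)
follows from \eqref{hsmall}.

Finally, let $X=X_1$ and let $\Sigma$ be injective. Since $e_+\ne e_-$, we
have $|\Sigma(x)-\Sigma(x')|\ge c\,{\rm dist}(x,x')$ on $\mathbb{S}$. If
$M$ is large and $|t_0|$ is small, then
\[
|\gamma-\Sigma|\le\tfrac c2|x|,\qquad
|\partial_x(\gamma-\Sigma)|\le\tfrac c2
\qquad\mbox{for }|x|\ge M\lambda,\ t_0<t\le0.
\]
So $\gamma-\Sigma$ has Lipschitz constant at most $c/2$ on this set.
Therefore $\gamma(\cdot,t)$ is injective there, and
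$|\gamma(x,t)|\ge c|x|/2$. In particular, $\gamma(\cdot,0)$ is a Jordan
curve. For $t<0$, both preimages of any double point lie in
$|x|\le M'\lambda$ for a fixed $M'$. On this interval, the rescaled curve
$\lambda^{-1}\gamma(\lambda y,t)$ is $C^1$-close to $X_1$ when $|t_0|$ is
small. By Theorem \ref{thm:main}(ii), there is exactly one double point.

The total curvature of $\gamma(t)$ is the sum of $2\Delta$ and the total
curvature of the smooth part of $\Sigma$. The exterior angle of $\Sigma$ at
$x=0$ is $2\Delta-2\pi\in(-\pi,\pi)$. By the theorem of turning tangents,
the total curvature of $\gamma(t)$ is $2\pi\pm2\pi$, with the plus sign when
$\Sigma$ is positively oriented. This proves (iii).
\end{proof}

\begin{rem}
We have not proved the existence of $X_j$ for $1<j<j_0$, or uniqueness for
a given $j$. We have also not excluded that the two rays of $X_1$ are
opposite; for large $j$ the limit curve has a genuine corner by Theorem
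\ref{thm:main}(iii). The initial curves in Theorem \ref{thm:closed} are
selected by the construction, and we do not prove that the singularities
are stable under perturbation.
\end{rem}

\end{document}
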